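\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BF}{\mathbb F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cat}{\operatorname{cat}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{quesI}{Question I}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Non-vanishing of homotopy groups]{On the non-vanishing of homotopy groups of closed manifolds and finite CW-complexes}
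\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Serre's theorem on the non-vanishing of homotopy groups to arbitrary fundamental groups: a connected finite CW-complex or closed manifold with only finitely many non-zero homotopy groups is aspherical. No finite generation of the higher homotopy groups is assumed. The main step is to show that if a regular cover of a finite complex has finite dimensional rational homology, then its deck group has finite rational cohomological dimension. For an orientable cover of a closed manifold, the deck group is then a rational Poincar\'e duality group.
\end{abstract}

\maketitle

\section*{Introduction}

A space can rarely have both finitely many cells and finitely many non-zero homotopy groups. By a theorem of Serre \cite{Se53}, completed at odd primes by Umeda \cite{Um59}, a simply connected finite CW-complex is either contractible or has $\pi_i\neq 0$ for infinitely many $i$. McGibbon and Neisendorfer \cite{MN84} proved Serre's conjecture that infinitely many of these groups contain torsion; see also Lannes and Schwartz \cite{LS86}. Once a fundamental group is allowed, the aspherical complexes are obvious exceptions. The problem is whether there are any others.

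Applied to the universal cover $\widetilde X$, the theorem of \cite{MN84} answers this whenever $\widetilde X$ has non-zero reduced homology modulo some prime. This includes the case where the groups $\pi_i(X)$ are finitely generated. But Damian \cite{Da09} and Su and Wu \cite{SW} have shown that finite generation often fails, and mod $p$ methods do not see rational vector spaces. For instance, the Eilenberg--MacLane space $K(\BQ,3)$ is a $4$-dimensional complex, namely a mapping telescope of $3$-spheres. As far as we know, it was undecided whether it can be the universal cover of a finite complex, up to homotopy. We settle the problem in general.

\begin{thmA}
Let $X$ be a connected finite CW-complex or a connected closed manifold. If $\pi_i(X)=0$ for all sufficiently large $i$, then $X$ is aspherical.
\end{thmA}

This follows from a more precise statement, in which part (b) is the new case.

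\begin{thmB}
Let $X$ be a connected finite CW-complex which is not aspherical, and let $r$ be the total dimension of the reduced homology $\widetilde H_*(\widetilde X;\BQ)$.
\begin{enumerate}
\item[(a)] If $r=0$, then for some prime $p$, infinitely many $\pi_i(X)$ contain an element of order $p$.
\item[(b)] If $0<r<\infty$, then for all but finitely many primes $p$, infinitely many $\pi_i(X)$ contain an element of order $p$.
\item[(c)] If $r=\infty$, then infinitely many $\pi_i(X)$ contain an element of infinite order.
\end{enumerate}
\end{thmB}

\begin{example}
Exceptional primes do occur in (b). The universal cover of the mapping torus of a degree $N$ self-map of $S^3$ is the localized sphere $S^3[1/N]$. Its homotopy groups have no $p$-torsion when $p$ divides $N$.
\end{example}

Our starting point is the method of Su and Wu. They relate the homology of a cover to the cohomology of the deck group $G$ by a universal coefficient spectral sequence. They control its terms by the fact that a $G$-module of finite rank becomes free after tensoring with the group ring \cite[Lemma 2.1, Theorems 2.6 and 3.5]{SW}. Part (b) comes from the top corner of this spectral sequence with $p$-adic coefficients. The difficulty is to show that there is a top corner, and this is the content of the next theorem.

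\begin{thmC}
Let $Y$ be a connected regular cover of a finite CW-complex $X$, with deck group $G$. Suppose that $H_*(Y;\BQ)$ is finite dimensional, and let $k$ be the largest degree in which it is non-zero. Then $G$ is of type FP over $\BQ$, and
$$\cd_\BQ G\le \dim X-k .$$
\end{thmC}

\begin{rem}
Stark \cite{St96} proved that $G$ is of type $FP_\infty$ when $Y$ is homotopy equivalent to a finite complex, but this does not bound the dimension. One cannot replace $\cd_\BQ$ by the virtual cohomological dimension, which is infinite for some groups acting freely and cocompactly on a product of a sphere and a Euclidean space \cite{FS93}.
\end{rem}

For manifolds we obtain duality. Earlier results of this kind, such as \cite{St95} and \cite[Theorem A]{SW}, assume that the group has finite virtual cohomological dimension.

\begin{thmD}
Let $M$ be a connected closed $n$-manifold.
\begin{enumerate}
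\item[(a)] Let $Y$ be a connected orientable regular cover of $M$ whose rational homology is finite dimensional, with top degree $k$. Then the deck group is a rational Poincar\'e duality group of dimension $n-k$.
\item[(b)] If all $\pi_i(M)$ are finitely generated, then $\pi_1(M)$ is a rational Poincar\'e duality group, and its finite subgroups have bounded order.
\end{enumerate}
\end{thmD}

The proof of Theorem C has two steps. First we carry out the untwisting of \cite[Lemma 2.1]{SW} on the level of chains and iterate it. This gives a resolution in which the generators of degree $n$ have size $O(n)$ in the word metric. Then we show that any group with such a resolution has finite rational dimension, using a random Voronoi decomposition.

The second step borrows from several sources. The principle that small volume forces small dimension goes back to Gromov \cite{Gr82}, and we were guided by its quantitative forms due to Papasoglu \cite{Pa20} and Nabutovsky \cite{Na22}. Averaging nerves over an invariant measure appears in the work of Braun and Sauer \cite{BS21}. Voronoi cells with exponential shifts are due to Miller, Peng and Xu \cite{MPX13}. The resampling argument is that of Moser and Tardos \cite{MT10}; see \cite{Be19} for equivariant versions. Chains of linear size also arise in connection with the Bass trace conjecture, and a form of Proposition \ref{prop-short} may be known in that context. We give a full proof of it without claiming priority.

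Theorem B does not produce torsion in case (c), so the following is left open here.

\begin{quesI}
Does every non-aspherical connected finite CW-complex have torsion in some higher homotopy group?
\end{quesI}

\section{Basic definitions and results}

We fix terminology and state the results that will be quoted. Our references are \cite{Br82} for group cohomology and \cite{FHT01} for rational homotopy theory.

\begin{defn}
The \textbf{rational cohomological dimension} $\cd_\BQ G$ is the projective dimension of the trivial $\BQ G$-module $\BQ$. The group $G$ is of \textbf{type FP over $\BQ$} if this module has a finite resolution by finitely generated projective modules. If moreover $H^*(G;\BQ G)$ is one dimensional and concentrated in degree $c$, then $G$ is a \textbf{rational Poincar\'e duality group} of dimension $c$.
\end{defn}

If $G$ is of type FP over $\BQ$ and $c=\cd_\BQ G$, then $H^c(G;\BQ G)\ne0$ \cite[VIII.6]{Br82}.

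For a finitely generated group $G$ we fix a word length $|\cdot|$ and put $d(g,g')=|g^{-1}g'|$. A \emph{based complex} is a non-negatively graded complex of free $\BQ G$-modules with a chosen homogeneous basis. For a basis element $e$ and $g\in G$, we say that $ge$ \emph{occurs} in a chain if its rational coefficient is non-zero.

\begin{defn}\label{defn-linear}
A based free resolution $P\to\BQ$ is \textbf{linearly controlled} if there are an integer $b\ge 1$ and weights $0\le w(e)\le b\deg e$ on the basis elements such that
\begin{equation}\label{eq-weight}
|g|+w(e')\le w(e)\qquad\text{whenever $ge'$ occurs in $\partial e$.}
\end{equation}
\end{defn}

Let $Y\to X$ be a connected regular cover with deck group $G$. For a $G$-module $V$ there is the Cartan--Leray spectral sequence
\begin{equation}\label{eq-ss}
E_2^{i,j}=H^i(G;H^j(Y;V))\Longrightarrow H^{i+j}(X;V).
\end{equation}
For a $\BQ G$-module $V$ its terms are $\Ext^i_{\BQ G}(H_j(Y;\BQ),V)$. Suppose that the Betti numbers $b_j$ of $Y$ are finite. Then $H^j(Y;V)=H^j(Y;\BQ)\otimes V$ with the diagonal action. For $V=\BQ G$ this module is free of rank $b_j$, so as in \cite[Lemma 2.1]{SW} we get
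\begin{equation}\label{eq-untwist}
E_2^{i,j}\cong H^i(G;\BQ G)^{b_j}.
\end{equation}

The next theorem has no finite type hypothesis.

\begin{thm}[{\cite[Theorem 1]{MN84}}]\label{thm-MN}
Let $Y$ be simply connected and let $p$ be a prime. Suppose that $H_i(Y;\BF_p)$ is non-zero for some $i>0$ and zero for all large $i$. Then $\pi_i(Y)$ contains an element of order $p$ for infinitely many $i$.
\end{thm}

The rational counterpart is also known. We recall how it follows from standard properties of the rational Lusternik--Schnirelmann category $\cat_0$.

\begin{lem}\label{lem-rational}
Let $Y$ be a simply connected CW-complex of finite dimension $m$. If $\pi_i(Y)\otimes\BQ=0$ for all large $i$, then $H_*(Y;\BQ)$ is finite dimensional.
\end{lem}

\begin{proof}
We use two facts about simply connected spaces. First, if $Z\to Z'$ is injective on rational homotopy groups, then $\cat_0Z\le\cat_0Z'$ \cite[Theorem 28.6]{FHT01}. Second, if $\pi_*(Z)\otimes\BQ$ is finite dimensional and $\cat_0Z$ is finite, then \cite[\S32]{FHT01}
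$$\dim\pi_{\rm even}(Z)\otimes\BQ\le\dim\pi_{\rm odd}(Z)\otimes\BQ\le\cat_0Z.$$

It suffices to show that every $\pi_j(Y_\BQ)$ is finite dimensional. Otherwise take the largest $j$ for which it is not, and a subspace $U\subset\pi_j(Y_\BQ)$ of dimension $2m+1$. Let $Z$ be the homotopy fiber of the natural map from the $(j-1)$-connected cover of $Y_\BQ$ to $K(\pi_j(Y_\BQ)/U,j)$. Then $Z$ is simply connected and $\pi_j(Z)=U$. Its total homotopy is finite dimensional and injects into $\pi_*(Y_\BQ)$. Hence $\cat_0Z\le m$ and $\dim U\le 2m$, a contradiction.
\end{proof}

\section{A technical theorem}

The aim of this section is Theorem \ref{thm-tech}, which bounds the dimension of a group with a linearly controlled resolution. We begin by constructing such resolutions.

Let $X$, $Y$ and $G$ be as in Theorem C; note that $G$ is finitely generated. Let $C=C_*(Y;\BQ)$ be the cellular chain complex, based by lifts of the cells of $X$. Let $K$ be the kernel of the augmentation $\epsilon\colon C\to\BQ$. Its homology $H=\widetilde H_*(Y;\BQ)$ is finite dimensional and lies in positive degrees. Fix a homogeneous basis of $H$.

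For a based complex $P$, let $H\boxtimes P$ be the free $\BQ G$-module on symbols $[x|e]$ of degree $\deg x+\deg e$, where $x$ and $e$ run over the bases of $H$ and $P$. We give $K\otimes_\BQ P$ the diagonal action.

\begin{lem}\label{lem-tensor}
There are a $\BQ G$-linear differential $\partial'$ on $H\boxtimes P$ and a $\BQ G$-linear quasi-isomorphism $I'\colon H\boxtimes P\to K\otimes P$ with the following properties.
\begin{enumerate}
\item[(a)] The elements $\partial'[x|e]$ and $I'[x|e]$ depend only on the part of $P$ in degrees at most $\deg e$.
\item[(b)] If $g[x'|e']$ occurs in $\partial'[x|e]$, then there are basis elements $e=e_0,e_1,\dots,e_l=e'$ and a factorization $g=g_1\cdots g_l$ such that $g_je_j$ occurs in $\partial e_{j-1}$ for each $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $K$ as a complex of vector spaces and choose, once and for all, a contraction onto $H$. This consists of chain maps $i\colon H\to K$ and $\pi\colon K\to H$, and a map $h$ of degree one on $K$, with
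$$\pi i=1,\qquad i\pi-1=\partial h+h\partial,\qquad hi=0,\quad \pi h=0,\quad h^2=0 .$$
The space $K\otimes P$ is the direct sum of the spaces $K\otimes ge$. Define
\begin{gather*}
I(g[x|e])=g\,i(x)\otimes ge,\qquad \Pi(y\otimes ge)=g[\pi(g^{-1}y)|e],\\
J(y\otimes ge)=g\,h(g^{-1}y)\otimes ge .
\end{gather*}
These maps form a $G$-equivariant contraction of $(K\otimes P,\partial\otimes1)$ onto $(H\boxtimes P,0)$.

The full differential of $K\otimes P$ is $\partial\otimes 1+\delta$, where $\delta(y\otimes z)=(-1)^{\deg y}y\otimes\partial z$. Since $\delta$ lowers the degree in $P$, the map $J\delta$ is locally nilpotent. The homological perturbation lemma \cite{Gu72} therefore says that
$$I'=\sum_{l\ge0}(J\delta)^lI\qquad\text{and}\qquad\partial'=\Pi\,\delta\, I'$$
are a chain homotopy equivalence and a differential. Property (a) is visible from these formulas. Property (b) holds because $J$ preserves each summand $K\otimes ge$.
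\end{proof}

\begin{prop}\label{prop-res}
Under the hypotheses of Theorem C, the module $\BQ$ has a linearly controlled resolution which is finitely generated in each degree.
\end{prop}

\begin{proof}
We construct an augmented based complex $P$ which is equal to the mapping cone of
$$\theta=(1\otimes\epsilon)\,I'\colon\ H\boxtimes P\longrightarrow K\subset C .$$
In other words,
\begin{equation}\label{eq-cone}
P_n=C_n\oplus(H\boxtimes P)_{n-1},\qquad \partial(c,u)=(\partial c+\theta u,\,-\partial'u).
\end{equation}
Start with $P_0=C_0$, $P_1=C_1$ and the augmentation of $C$. As $H$ lies in positive degrees, Lemma \ref{lem-tensor}(a) shows that the right hand sides of \eqref{eq-cone} involve only $P_{\le n-2}$. So \eqref{eq-cone} defines $P$ by induction, and each $P_n$ has finite rank. We have $\partial^2=0$ on $P_n$ because, up to degree $n$, the formulas describe the cone of the chain map $H\boxtimes P_{\le n-1}\to C$.

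Let $\overline P$ be the kernel of $\epsilon\colon P\to\BQ$. It is the cone of $\theta\colon H\boxtimes P\to K$. Now $I'$ is a quasi-isomorphism, and $1\otimes\epsilon\colon K\otimes P\to K$ is onto with kernel $K\otimes\overline P$. Thus
$$H_n(\overline P)\cong H_{n-1}(K\otimes\overline P)\cong\bigoplus_{j\ge1}H_j\otimes H_{n-1-j}(\overline P).$$
By induction $\overline P$ is acyclic, so $P$ is a resolution.

Let $m=\dim X$. Since $C$ vanishes above degree $m$, the map $\theta$ is non-zero on only finitely many basis elements. Hence there is an integer $a\ge1$ such that $|g|\le a$ whenever $gc'$ occurs in some $\partial c$ or some $\theta[x|e]$, where $c,c'$ are basis elements of $C$. Put $b=a(m+1)$ and define recursively
$$w(c)=a\deg c,\qquad w([x|e])=w(e)+b .$$
The basis element $[x|e]$ of $P$ has larger degree than $e$, so $w\le b\deg$.

We check \eqref{eq-weight} by induction on the degree. It is clear for $\partial c$. If $gc'$ occurs in $\theta[x|e]$, then $|g|+w(c')\le a+am\le w([x|e])$. If $g[x'|e']$ occurs in $\partial'[x|e]$, then Lemma \ref{lem-tensor}(b) and the induction hypothesis give
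$$|g|\le w(e)-w(e')=w([x|e])-w([x'|e']).\qedhere$$
\end{proof}

We turn to the second step. Now $G$ is any finitely generated group and $b\geq 1$ is a fixed integer. Choose $D\ge2$ such that a ball of integer radius $\rho$ has at most $D^\rho$ elements. Let $n$ be a large integer and put $T=bn$. Write $U_v$ for the closed ball of radius $3T$ about $v\in G$.

The \emph{length} of a tuple $\sigma=(v_0,\dots,v_j)\in G^{j+1}$ is $\sum_{i=1}^j d(v_{i-1},v_i)$. Repeated entries are allowed. Call $\sigma$ \emph{short} if $j\le n$ and its length is at most $T$. Faces of short tuples are short.

Let $\sigma$ be short, let $t=(t_0,\dots,t_j)$ be a point of the standard simplex $\Delta^j$, and let $\xi\in[0,T]^G$. For $g\in G$ put
$$\rho_g(t)=\sum_it_i\,d(g,v_i).$$
We say that $g$ \emph{wins} at $t$ if its \emph{score} $\xi_g-\rho_g(t)$ is maximal among all elements of $G$. The score of $v_0$ is at least $-T$. If $g\notin U_{v_0}$, then $\rho_g(t)>2T$ and its score is below $-T$. So winners exist, they lie in $U_{v_0}$, and they are determined by $\xi|_{U_{v_0}}$. The winning score lies in $[-T,T]$.

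Let $E_v\subset[0,T]^G$ be the closed set of those $\xi$ for which some short tuple $(v_0,\dots,v_n)$ with $v_0=v$ has a point with at least $n+1$ winners. Give $[0,T]^G$ the product measure in which every coordinate has the density
$$\varphi(y)=\kappa\beta\exp(-\beta y)\quad(0\le y\le T),\qquad \beta=4\log D,\quad\kappa=(1-D^{-4T})^{-1}.$$

\begin{lem}\label{lem-prob}
The probability $q$ of $E_v$ is at most $C_0^{\,n}\,n^{-n/2}$, where $C_0$ depends only on $D$ and $b$.
\end{lem}

\begin{proof}
Extend $\varphi$ by zero to $\BR$, and let $F$ be its distribution function. On $[0,T]$ we have $F+\varphi/\beta=\kappa$, so $F+\varphi/\beta\le\kappa$ everywhere. Also
$$\kappa^{-|U_v|}\ge1-D^{3T}D^{-4T}\ge1/2.$$
Expanding a product, we find that for any real numbers $y_g$,
\begin{equation}\label{eq-sum}
\sum_{\substack{A\subset U_v\\|A|=n+1}}\ \prod_{g\in A}\varphi(y_g)\prod_{g\in U_v\setminus A}F(y_g)
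\le\beta^{n+1}\prod_{g\in U_v}\Bigl(F(y_g)+\frac{\varphi(y_g)}{\beta}\Bigr)\le2\beta^{n+1}.
\end{equation}

Fix a short tuple $(v_0,\dots,v_n)$ with $v_0=v$, and put $\ell_i=d(v_{i-1},v_i)$. We use the coordinates $s_i=t_i+\dots+t_n$ on $\Delta^n$. They range over the region $1\ge s_1\ge\dots\ge s_n\ge0$, which has volume $1/n!$. In these coordinates
$$\rho_g=d(g,v_0)+\sum_{i=1}^ns_i\bigl(d(g,v_i)-d(g,v_{i-1})\bigr).$$
For $A\subset U_v$ with $|A|=n+1$, consider the affine map
$$\Psi_A\colon\BR^n\times\BR\to\BR^A,\qquad(s,u)\mapsto(u+\rho_g(s))_{g\in A}.$$
In its linear part, the column of $u$ consists of ones, and the entries in the column of $s_i$ are at most $\ell_i$ in absolute value. Since $\sum\ell_i\le bn$, Hadamard's inequality and the inequality of the means give
\begin{equation}\label{eq-det}
|\det\Psi_A|\le(n+1)^{(n+1)/2}\,\ell_1\cdots\ell_n\le(n+1)^{(n+1)/2}\,b^n .
\end{equation}

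Suppose that all elements of $A$ win at $s$, with score $u$. Then $\xi|_A=\Psi_A(s,u)$, and $\xi_g\le u+\rho_g(s)$ for $g\in U_v\setminus A$. If $\Psi_A$ is singular, its image is a null set, so such a point exists with probability zero. Otherwise $\xi|_A$ determines $(s,u)$. By independence and a change of variables, the probability is then at most
$$|\det\Psi_A|\int_{\Delta^n}\int_{-T}^T\ \prod_{g\in A}\varphi(u+\rho_g(s))\prod_{g\in U_v\setminus A}F(u+\rho_g(s))\;du\,ds .$$
Sum over $A$ and apply \eqref{eq-sum} and \eqref{eq-det}. The given tuple has a point with at least $n+1$ winners with probability at most
$$4T\,\beta^{n+1}\,b^n\,(n+1)^{(n+1)/2}/\,n!\,.$$

There are at most $2^{T+n}$ choices of $(\ell_1,\dots,\ell_n)$, and at most $D^T$ tuples starting at $v$ for each choice. The lemma follows from $T=bn$ and $n!\ge(n/3)^n$.
\end{proof}

The bound decays faster than any exponential, while each $E_v$ shares coordinates with only exponentially many others. This allows us to avoid all of them at once. Let $G$ act on $[0,T]^G$ by $(\gamma\xi)_g=\xi_{\gamma^{-1}g}$, so that $\gamma E_v=E_{\gamma v}$.

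\begin{lem}\label{lem-measure}
For $n$ large there is a $G$-invariant Borel probability measure $\nu$ on $[0,T]^G$ with $\nu(E_v)=0$ for all $v$.
\end{lem}

\begin{proof}
We follow the resampling argument of \cite{MT10}. Call $v$ and $v'$ \emph{neighbours} if $U_v\cap U_{v'}\ne\emptyset$. Every $v$ has at most $R=D^{6T}$ neighbours, itself included. By Lemma \ref{lem-prob} we may take $n$ so large that $3Rq<1$.

Take samples $\xi_g^{(0)},\xi_g^{(1)},\dots$ with density $\varphi$ for every $g$, and uniform marks $\mu_{v,1},\mu_{v,2},\dots\in[0,1]$ for every $v$, all independent. Start with $\xi_g=\xi_g^{(0)}$. In round $r$ we \emph{treat} each $v$ such that the current $\xi$ lies in $E_v$ and $\mu_{v,r}<\mu_{v',r}$ for all neighbours $v'\ne v$. Treating $v$ means replacing $\xi_g$ by its next sample, for every $g\in U_v$. The balls treated in one round are disjoint.

We claim that almost surely each $v$ is treated only finitely often. To a treatment of $v$ we attach a tree whose root is labelled $v$. Run through the earlier rounds in reverse order. If a vertex $v'$ treated in such a round is a neighbour of a label already in the tree, attach a node labelled $v'$ as a child of a deepest node with such a label. Ties are broken by any fixed rule. The resulting tree is finite. Of two nodes whose labels are neighbours, the one treated earlier is strictly deeper. In particular the children of a node have distinct labels. So there are at most $\binom{Rs}{s}\le(3R)^s$ possible trees with $s$ nodes.

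Consider a node with label $v'$, and let $g\in U_{v'}$. Every earlier treatment which changed $\xi_g$ appears in the tree. Hence the value of $\xi_g$ just before the treatment at this node was $\xi_g^{(j)}$, where $j$ is the number of deeper nodes whose ball contains $g$. Thus the tree prescribes, for each node, a set of samples which must satisfy the event of that node. These sets are pairwise disjoint. A given tree with $s$ nodes therefore arises with probability at most $q^s$.

Different treatments of $v$ give different trees, because they have different numbers of nodes labelled $v$. So the expected number of treatments of $v$ is at most $\sum_{s\ge1}(3Rq)^s<\infty$. This proves the claim.

It follows that almost surely every coordinate of $\xi$ is eventually constant. Almost surely each $v$ has the smallest mark among its neighbours in infinitely many rounds, so the limit lies in no $E_v$. The resampling procedure is equivariant, and we take $\nu$ to be the distribution of the limit.
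\end{proof}

Let $B_j=\BR[G^{j+1}]$ be the standard resolution, and let $B^{\rm sh}\subset B$ be the $G$-subcomplex spanned by the short tuples. Let $\Lambda_j=\bigwedge^{j+1}\BR G$ be the oriented chain complex of the full simplex on $G$. By antisymmetrization $\Lambda_j$ is a direct summand of $B_j$. Hence $\Lambda$ is a projective resolution of $\BR$ over $\BR G$.

\begin{prop}\label{prop-short}
For $n$ large there is an augmentation preserving $\BR G$-chain map $f\colon B^{\rm sh}\to\Lambda$ which is zero in degree $n$.
\end{prop}

\begin{proof}
Let $\xi$ lie in no $E_v$, and let $\sigma=(v_0,\dots,v_j)$ be short. The sets
$$\{t\in\Delta^j: g\text{ wins at }t\},\qquad g\in U_{v_0},$$
form a finite cover of $\Delta^j$ by compact convex polyhedra. Its nerve $\mathcal N_\xi(\sigma)$ is a finite simplicial complex with vertices in $U_{v_0}$, and it is contractible by the nerve theorem. If $\tau$ is a face of $\sigma$, then $\mathcal N_\xi(\tau)\subset\mathcal N_\xi(\sigma)$. By repeating its last entry, we see that $\sigma$ is a face of a short tuple with $n+1$ entries. As $\xi\notin E_{v_0}$, it follows that $\dim\mathcal N_\xi(\sigma)\le n-1$.

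Define $f_\xi(\sigma)\in\Lambda_j$ by induction on $j$, as the chain of least Euclidean norm on $\mathcal N_\xi(\sigma)$ with boundary $f_\xi(\partial\sigma)$. For $j=0$ we ask instead for augmentation $1$. This chain exists because the nerve is acyclic, and it is unique. So $f_\xi$ is an augmentation preserving chain map, and uniqueness gives $f_{\gamma\xi}(\gamma\sigma)=\gamma f_\xi(\sigma)$ for $\gamma\in G$. It is zero in degree $n$ because the nerves have no $n$-simplices.

The chain $f_\xi(\sigma)$ depends only on the nerves of $\sigma$ and its faces. Membership of a given simplex in such a nerve is a closed condition on $\xi$. Thus $\xi\mapsto f_\xi(\sigma)$ is a Borel function with finitely many values. With $\nu$ as in Lemma \ref{lem-measure}, the finite sum
$$f(\sigma)=\int f_\xi(\sigma)\,d\nu(\xi)$$
defines the required map. It is equivariant because $\nu$ is invariant.
\end{proof}

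\begin{thm}\label{thm-tech}
If a finitely generated group $G$ has a linearly controlled resolution, then $\cd_\BQ G<\infty$.
\end{thm}

\begin{proof}
Let $P$, $w$ and $b$ be as in Definition \ref{defn-linear}. Define an $\BR G$-chain map $\iota\colon\BR\otimes P\to B$ on basis elements by $\iota(e)=\epsilon(e)\cdot(1)$ in degree zero and by $\iota(e)=1*\iota(\partial e)$ in higher degrees. Here $1*{}$ puts the identity of $G$ in front of each tuple.

By induction, $\iota(e)$ is a combination of tuples which start at $1$ and have length at most $w(e)$. Indeed, a term $ge'$ of $\partial e$ contributes tuples $(1,g,\dots)$ of length at most $|g|+w(e')\le w(e)$.

Choose $n$ as in Proposition \ref{prop-short}. In degrees at most $n$, the image of $\iota$ lies in $B^{\rm sh}$. So $f\iota$ is defined in these degrees, and it is zero in degree $n$. Extending it by zero gives an augmentation preserving chain map $\BR\otimes P\to\Lambda$. Both complexes are projective resolutions of $\BR$, so this map is a homotopy equivalence. Since it vanishes in all degrees $i\ge n$, we get $H^i(G;V)=0$ for $i\ge n$ and every $\BR G$-module $V$. Finally, every $\BQ G$-module $V$ is a direct summand of $\BR\otimes_\BQ V$.
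\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition \ref{prop-res} and Theorem \ref{thm-tech}, the module $\BQ$ has a resolution of finite type and $c=\cd_\BQ G$ is finite. So $G$ is of type FP over $\BQ$. Take $V=\BQ G$ in \eqref{eq-ss}. The $E_2$-term vanishes for $i>c$ and for $j>k$, so \eqref{eq-untwist} gives
\begin{equation}\label{eq-corner}
H^{c+k}(X;\BQ G)\cong H^c(G;\BQ G)^{b_k}\ne0,\qquad H^i(X;\BQ G)=0\quad(i>c+k).
\end{equation}
Hence $c+k\le\dim X$.
\end{proof}

\section{The manifold case}

A closed manifold has the homotopy type of a finite CW-complex, so Theorem C applies to its covers. We combine it with Poincar\'e duality, as in \cite[Theorem 3.5]{SW}.

\begin{proof}[Proof of Theorem D]
(a) Let $G$ be the deck group. It is of type FP over $\BQ$ by Theorem C; put $c=\cd_\BQ G$. Poincar\'e duality in $Y$ gives
$$H^i(M;\BQ G)\cong H^i_c(Y;\BQ)\cong H_{n-i}(Y;\BQ).$$
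So the highest non-zero degree of $H^*(M;\BQ G)$ is $n$, where the dimension is one, and the lowest is $n-k$. Comparing with \eqref{eq-corner}, we find that $c=n-k$ and that $H^c(G;\BQ G)$ is one dimensional.

Let $c'$ be the least degree with $H^{c'}(G;\BQ G)\ne0$. By \eqref{eq-untwist} the $E_2$-term vanishes for $i<c'$. Hence $E_2^{c',0}$ survives, and $c'$ is the lowest non-zero degree of $H^*(M;\BQ G)$. Thus $c'=n-k=c$.

(b) The universal cover is finite dimensional and has finitely generated homotopy groups, so its total homology is finitely generated. Part (a) therefore applies to it. Moreover $\pi_1(M)$ is of type $FP_\infty$ over $\BZ$, by \cite{St96} or \cite[Proposition 1.6]{SW}. Kropholler \cite[\S5]{Kr93} proved that in a group of type $FP_\infty$ with finite rational cohomological dimension, the finite subgroups have bounded order.
\end{proof}

\section{The finite CW-complex case}

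We now show that finite dimensional rational homology of a cover can be detected modulo almost every prime.

\begin{thm}\label{thm-modp}
Let $Y$ be a connected regular cover of a finite CW-complex $X$. If $\widetilde H_*(Y;\BQ)$ is finite dimensional and non-zero, then $\widetilde H_*(Y;\BF_p)\ne0$ for all but finitely many primes $p$.
\end{thm}

\begin{proof}
The deck group $G$ is finitely generated. So there is an $N\ge1$ such that, in a homogeneous basis, $G$ acts on $H^*(Y;\BQ)$ by matrices over $\BZ[1/N]$. Let $p$ be a prime not dividing $N$, and suppose that $\widetilde H_*(Y;\BF_p)=0$.

Call a finite dimensional representation of $G$ over the $p$-adic field $\BQ_p$ \emph{bounded} if it contains an invariant $\BZ_p$-lattice. Duals and tensor products of bounded representations are bounded. By the choice of $p$, each $H^j(Y;\BQ_p)$ is bounded.

Let $V$ be bounded, with invariant lattice $L$. The reduced cochain complex of $Y$ with coefficients in $L$ is the inverse limit of those with coefficients in $L/p^sL$. These are acyclic and the bonding maps are onto, so $\widetilde H^*(Y;L)=0$. By \eqref{eq-ss}, the map $H^*(G;L)\to H^*(X;L)$ is an isomorphism. Since $X$ is finite, $H^*(X;V)=H^*(X;L)\otimes\BQ$. We conclude that
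\begin{equation}\label{eq-onto}
H^*(G;V)\to H^*(X;V)\ \text{ is onto for every bounded }V.
\end{equation}

We have $H^0(G;\BQ_p)\neq0$, and $\cd_\BQ G<\infty$ by Theorem C. So there is a largest integer $c\ge0$ such that $H^c(G;V)\ne0$ for some bounded $V$. Fix such a $V$. Let $k\ge1$ be the top degree of $H^*(Y;\BQ_p)$, and put
$$W=H^k(Y;\BQ_p),\qquad V'=W^*\otimes_{\BQ_p} V.$$
In the spectral sequence \eqref{eq-ss} for $V'$, all the modules $H^j(Y;V')$ are bounded. So $E_2^{i,j}=0$ if $i>c$ or $j>k$, and
$$H^{c+k}(X;V')\cong H^c(G;W\otimes_{\BQ_p} W^*\otimes_{\BQ_p} V).$$
In characteristic zero the trace splits the trivial representation off $W\otimes_{\BQ_p} W^*$. Thus the right hand side contains $H^c(G;V)\ne0$. By \eqref{eq-onto} we get $H^{c+k}(G;V')\ne0$, which contradicts the maximality of $c$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The universal cover $\widetilde X$ is simply connected, finite dimensional and not contractible.

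If $r=0$, its reduced integral homology is a non-zero torsion group. By the universal coefficient theorem, $\widetilde H_*(\widetilde X;\BF_p)\ne0$ for some prime $p$. If $0<r<\infty$, the same holds for all but finitely many $p$, by Theorem \ref{thm-modp}. In both cases Theorem \ref{thm-MN} applies to $\widetilde X$, which proves (a) and (b). Part (c) is Lemma \ref{lem-rational}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $X$ is a finite CW-complex. If it is not aspherical, then each of the three cases of Theorem B gives infinitely many non-zero homotopy groups.
\end{proof}

\begin{rem}
Theorems A and B also hold for connected finitely dominated complexes $X$. Indeed $X\times S^1$ has the homotopy type of a finite complex \cite{Ma65}, and its universal cover is homotopy equivalent to that of $X$.
\end{rem}

\end{document}
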